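\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\DEG}{\mathsf{DEG}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sK}{\mathsf K}
\newcommand{\se}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pw}{{\otimes(p-1)}}
\DeclareMathOperator{\Var}{Var}
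\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The Exact Trade-off Between Degree and Energy in Pure Spherical Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal energy of degree $D$ polynomial algorithms for the pure spherical $p$-spin model. For fixed $D$ it is an explicit finite-dimensional maximum, strictly below the algorithmic threshold $\ALG(p)$. For $1\ll D\le N/\mathrm{polylog}(N)$ it equals $\ALG(p)\big(1-(1+o(1))\big(\frac{3\pi(p-2)}{2p\log D}\big)^2\big)$. We also find the optimal success probability of stable algorithms at every energy. The proof compares the Hermite spectrum of an algorithm with that of its cavity field.
\end{abstract}

\maketitle

\section{Introduction}

Fix $p\ge3$ and let $G\in(\R^N)^{\otimes p}$ have independent standard Gaussian entries. The pure spherical $p$-spin Hamiltonian is $H_N(\sigma)=N^{-(p-1)/2}\la G,\sigma^{\otimes p}\ra$, for $|\sigma|=\sqrt N$. We rescale to the unit ball and study the energy per site
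\[
h(x)=H_N(\sqrt Nx)/N=N^{-1/2}\la G,x^{\otimes p}\ra,\qquad |x|\le1 .
\]
Efficient algorithms are believed to stop short of the maximum of $h$, at the threshold
\[
\ALG=\ALG(p)=2\sqrt{(p-1)/p}.
\]
Hessian ascent \cite{Sub} and message passing \cite{Mon,AMS} reach this value. Huang and Sellke \cite{HS1,HS2} proved that Lipschitz algorithms cannot exceed it. For low degree polynomials, overlap gap arguments exclude near-optimal energies when $p$ is even \cite{GJW,HS3}, but they do not locate the threshold. Sellke \cite{Sel} showed that constant degree polynomials, and more generally $O(1)$-stable algorithms, cannot exceed $\ALG$.

We determine how far these algorithms actually get. For each constant degree we give the exact threshold, which is smaller than $\ALG$. For degrees growing almost linearly in $N$ we give the distance to $\ALG$ with its sharp constant.

\subsection{Statement of Results}

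An \emph{algorithm} is a measurable map $A=A(G,\omega)$ into the unit ball of $\R^N$, where $\omega$ is independent randomness. A \emph{degree $D$ polynomial} is a map $F(G,\omega)\in\R^N$ whose coordinates have degree at most $D$ in $G$. It is \emph{$C$-regular} if $\E|F|^2\le C$, and its \emph{rounding} is the algorithm $F/\max(1,|F|)$.

\begin{definition}[\cite{Sel}]
Let $G,G'$ be $(1-\eps)$-correlated. An algorithm is \emph{$S$-stable} if $\E|A(G,\omega)-A(G',\omega)|^2\le S\eps$ for all $\eps\in(0,1]$. A sequence of algorithms is \emph{asymptotically $S$-stable} if, for each $\eps$, this holds for all large $N$.
\end{definition}

The rounding of a $C$-regular degree $D$ polynomial is $2CD$-stable. The main theorem of \cite{Sel} states that $\PP[h(A)\ge E]\to0$ for asymptotically $S$-stable algorithms, whenever $S$ and $E>\ALG$ are fixed.

For a summable nonnegative sequence $w=(w_d)_{d\ge0}$, let $w^{*(p-1)}$ be its convolution power and set
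\[
\cE(w)=\sqrt p\,\sum_{d\ge1}\sqrt{w_d\,(w^{*(p-1)})_{d-1}} .
\]
With $w$ ranging over probability vectors and $\inf\emptyset=\infty$, define
\[
\ALG_D=\max\{\cE(w): w_d=0\text{ for }d>D\},\qquad
\DEG(E)=\inf\Big\{\sum_d d\,w_d:\cE(w)\ge E\Big\}.
\]
Our first theorem gives exact answers in the setting of \cite{Sel}. Part (a) needs no regularity assumption.

\begin{theorem}\label{thm:exact}
Fix $D\ge1$ and $S,E,\eps>0$, and let $N\to\infty$.
\begin{enumerate}[label=(\alph*)]
\item If $A=\lambda F$ is an algorithm, with $F$ a degree $D$ polynomial and $\lambda=\lambda(G,\omega)$ any scalar, then $\PP[h(A)\ge\ALG_D+\eps]\to0$. There are rounded $1$-regular degree $D$ polynomials with $h(A)\to\ALG_D$ in probability.
\item Asymptotically $S$-stable algorithms satisfy
\[
\limsup_{N\to\infty}\PP[h(A)\ge E]\le\min\Big(1,\frac{S}{2\,\DEG(E)}\Big).
\]
There are $S$-stable algorithms reaching energy $E-o(1)$ with at least this probability, up to $o(1)$.
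\end{enumerate}
\end{theorem}

The second theorem is non-asymptotic, so the stability and the degree may grow with $N$. Let
\[
\kappa=\Big(\frac{3\pi(p-2)}{2p}\Big)^2\ALG .
\]

\begin{theorem}\label{thm:main}
There is $c=c(p)>0$ such that the following holds for every $\eta>0$, with some $C=C(p,\eta)$.
\begin{enumerate}[label=(\alph*)]
\item If $S\ge1$ and $C\le\Lambda\le N$, then every $S$-stable algorithm satisfies
\[
\PP\Big[h(A)\ge\ALG-\frac{\kappa-\eta}{\log^2\Lambda}+C\Big(\frac\Lambda N\Big)^c\Big]\le\frac S\Lambda .
\]
\item If $C\le D\le N$, then some rounded $1$-regular degree $D$ polynomial satisfies
\[
\PP\Big[h(A)\ge\ALG-\frac{\kappa+\eta}{\log^2D}\Big]\ge1-\frac1{\log D}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $D\to\infty$ with $D\le N/(\log N)^{C(p)}$. Rounded $O(1)$-regular degree $D$ polynomials reach energy $\ALG-a/\log^2D$ with probability $o(1)$ if $a<\kappa$. They can reach it with probability $1-o(1)$ if $a>\kappa$.
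\item If $S=o(N)$ and $E>\ALG$, then $S$-stable algorithms reach energy $E$ with probability $o(1)$.
\item We have $\ALG-\ALG_D\sim\kappa/\log^2D$ as $D\to\infty$, and $\log\DEG(\ALG-\eps)\sim\sqrt{\kappa/\eps}$ as $\eps\downarrow0$. Moreover $\DEG(E)=\infty$ for $E\ge\ALG$.
\end{enumerate}
\end{corollary}

By the last assertion, the case $E>\ALG$ of Theorem~\ref{thm:exact}(b) is the theorem of \cite{Sel}.

\subsection{Discussion}

Polynomials of degree $O_\eps(N)$ come within $\eps$ of the ground state \cite{HS3}, so the range in Corollary~\ref{cor:main}(b) is optimal. For degrees between $N/\mathrm{polylog}(N)$ and $o(N)$ we obtain the leading term $\ALG$ but not the correction. In the different problem of spiked matrix estimation, the optimal low degree error was found in \cite{MW} for constant degree, and in \cite{FJSW} for degree $o(N)$ under a stability condition.

Corollary~\ref{cor:main}(a) shows that at precision $1/\log^2N$, degree is not a proxy for running time. Indeed, $k=\lceil\log^3N\rceil$ gradient evaluations beat all the polynomials it covers. To see this, consider the following version of the incremental algorithms in \cite{Sub,AMS}. Fix a unit vector $v_1$, put $x_j=k^{-1/2}(v_1+\dots+v_j)$, and let $v_{j+1}$ be the direction of the component of $\nabla h(x_j)$ orthogonal to $v_1,\dots,v_j$. With $T_j=x_j^\pw-x_{j-1}^\pw$, step $j$ uses only the projection of $G$ onto $\{\mathrm{Sym}(u\otimes T_j):u\perp v_1,\dots,v_j\}$. These spaces are mutually orthogonal, so the projection has length $r_j\sim\chi_{N-j}$, and the rest of $G$ stays conditionally Gaussian. Hence
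\[
h(x_k)=\sum_{j<k}r_j|T_j|\sqrt{p/(kN)}+O_\PP(N^{-1/2})\ge\ALG-O_\PP(\log^{-3}N).
\]

\subsubsection*{Discussion of Proof Technique}

The proof in \cite{Sel} converts a stable algorithm into a Lipschitz one and then applies the branching overlap gap property. We use neither step, and work with Gaussian integration by parts.

Several ingredients have earlier relatives. Our cavity field is a gradient with its Onsager term removed, as in message passing \cite{AMS}, and its link with Hermite degree is familiar from tree expansions \cite{MW,JP}. Section~\ref{sec:hard} uses a potential argument in the spirit of the pinning lemma \cite{Mon08,RT}. Section~\ref{sec:alg} moves through successive bands, following Subag \cite{Sub}. Section~\ref{sec:exact} uses a vector-valued form of the decompositions of Gaussian polynomials in \cite{Kane,DS,HMP,Jones}. A correction with constant $\pi^2/6$ between a sum and a maximum, as in Section~\ref{sec:deferred}, also appears in \cite{AC}.

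\subsection{From Optimization to Degree Distributions}

We first explain informally where $\cE$ comes from. The energy of $A$ is close to $\sqrt p\,\la A,Z\ra$, where the cavity field $Z$ is the image of $A^\pw$ under a near-isometry that raises Hermite degree by one. Let $w_d$ be the weight of $A$ in degree $d$. If overlaps between outputs on correlated inputs concentrate, then degrees add under tensor products, so $Z$ has weights $(w^{*(p-1)})_{d-1}$. Cauchy--Schwarz in each degree then bounds the energy by $\cE(w)$. The main difficulty is that stable algorithms need not have concentrated overlaps.

Let $Y(q)=\sqrt{p(p-1)}\,q^{p/2-1}$. Direct integration gives
\begin{equation}\label{eq:Y}
\int_q^1Y=(1-q^{p/2})\ALG,\qquad
\frac{\pi^2}{12}\Big(\int_q^1\big(Y'^2/Y\big)^{1/3}\Big)^3=(1-q^{p/6})^3\kappa .
\end{equation}
If a sum of independent samples from $w$ could be replaced by their maximum, $\cE(w)$ would become $\int_0^1Y=\ALG$. This replacement requires $w$ to be spread over many scales, and only $\log D$ scales are available. The next two propositions quantify the loss. They are proved in Section~\ref{sec:deferred}. We write $\hat w(s)=\int e^{-sa}w(da)$.

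\begin{proposition}\label{prop:upper}
For $\eta>0$ there is $C$ such that the following holds for $\Lambda\ge C$ and $\vartheta\ge0$. Let $w,z$ be finite measures on $[0,\infty)$ with $\hat w(0)\le1$, $\int a\,w(da)\le\Lambda$, and $\hat z(s)\le e^{-s}\hat w(s)^{p-1}+\vartheta^2$ for all $s>0$. Then there is a positive function $g$, with $g$ and $1/g$ bounded, such that
\[
\frac12\int\frac{dw}g+\frac p2\int g\,dz\le\ALG-\frac{\kappa-\eta}{\log^2\Lambda}+C\vartheta .
\]
\end{proposition}

For $q\ge0$ and a sequence $w$, let $\mathbf 1_0$ be the unit mass at $0$ and put
\begin{equation}\label{eq:Eq}
z_d=\big((q\mathbf 1_0+w)^{*(p-1)}-q^{p-1}\mathbf 1_0\big)_{d-1},\qquad \cE_q(w)=\sqrt p\,\sum_{d\ge1}\sqrt{w_dz_d}.
\end{equation}
Thus $\cE_0=\cE$.

\begin{proposition}\label{prop:lower}
Fix $q\in(0,1)$. As $D\to\infty$, there are $w_0,\dots,w_D>0$ with sum $1-q$ such that
\[
\cE_q(w)\ge(1-q^{p/2})\ALG-\frac{(1-q^{p/6})^3\kappa+o(1)}{\log^2D}.
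\]
\end{proposition}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Parts (a) and (b) follow from Theorem~\ref{thm:main}, with $\Lambda=D\log D$ and $\Lambda=\sqrt{SN}$ respectively (we may assume $S\ge1$). For (c), apply Proposition~\ref{prop:upper} with $z_d=(w^{*(p-1)})_{d-1}$ and $\vartheta=0$. By the AM--GM inequality, $\cE(w)\le\ALG-(\kappa-o(1))/\log^2\Lambda$ whenever $w$ has mean at most $\Lambda$. Conversely, Theorems~\ref{thm:main}(b) and~\ref{thm:exact}(a) give $\ALG_D\ge\ALG-(\kappa+o(1))/\log^2D$. Finally, $\DEG(\ALG_D)\le D$.
\end{proof}

\section{Technical Preliminaries}

\subsection{Gaussian Analysis}

Constants $c,C>0$ depend only on $p$ unless stated otherwise. We write $|\cdot|$ and $\la\cdot,\cdot\ra$ for the Euclidean norm and inner product of tensors, and $\|f\|^2=\E|f|^2$. Gradients are taken in $G$, whose law is $\gamma$. The class $C_b^\infty$ consists of smooth functions that are bounded together with each derivative.

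We use standard facts from \cite{Nua}. The divergence $\delta u=\la G,u\ra-\dv u$ is the adjoint of $\nabla$, and
\begin{equation}\label{eq:delta}
\delta(fu)=f\,\delta u-\la\nabla f,u\ra,\qquad \E[\delta u\,\delta u']=\E\la u,u'\ra+\E\Tr(\nabla u\nabla u').
\end{equation}
The operator $\cL=\delta\nabla$ equals $d$ on the $d$-th Wiener chaos, whose projection is $\Pi_d$. With $\Gamma(f,g)=\sum_a\partial_af\otimes\partial_ag$,
\begin{equation}\label{eq:leibniz}
\cL(f\otimes g)=\cL f\otimes g+f\otimes\cL g-2\Gamma(f,g).
\end{equation}
For $t>0$, the semigroup $P_t=e^{-t\cL}$ maps bounded functions into $C_b^\infty$, and $\|\nabla P_tf\|^2\le\|f\|^2/t$. Let $G_t$ be $e^{-t}$-correlated with $G$. Then
\begin{equation}\label{eq:NS}
\E|A(G)-A(G_t)|^2=2\sum_d(1-e^{-td})\|\Pi_dA\|^2 .
\end{equation}
Hence $A$ is $S$-stable if and only if $2\|\nabla A\|^2\le S$, where the expectation includes $\omega$.

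Let $\sK=N^{-1/2}\max_{|x_i|\le1}\la G,x_1\otimes\dots\otimes x_p\ra$. It is $N^{-1/2}$-Lipschitz and has bounded mean by a net argument. So its moments are bounded, and $\PP[\sK>K_0]\le e^{-N}$ for some $K_0=K_0(p)$. On the unit ball, $|h|\le\sK$ and $h$ is $p\sK$-Lipschitz.

\subsection{The Cavity Field}

For a symmetric $(p-1)$-tensor $T$, let $\iota_iT=\mathrm{Sym}(e_i\otimes T)$. We have $p|\iota_iT|^2=|T|^2+(p-1)|T(e_i,\cdot)|^2$ and $\iota_i^\top u=(\mathrm{Sym}\,u)(e_i,\cdot)$. Therefore
\begin{equation}\label{eq:iota}
\sum_{i=1}^N\iota_i^\top\iota_i=\frac{N+p-1}p\,I,\qquad\sum_{i=1}^N\iota_i\iota_i^\top\preceq I .
\end{equation}
If $T$ is a function of $G$, define $VT\in\R^N$ by $(VT)_i=\sqrt{p/N}\,\delta(\iota_iT)$. The operator $V$ maps chaos $d$ into chaos $d+1$. The \emph{cavity field} of $A$ is $VA^\pw$.

\begin{lemma}\label{lem:V}
Let $A,T,T'$ be polynomials or elements of $C_b^\infty$.
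\begin{enumerate}[label=(\alph*)]
\item $|\E\la VT,VT'\ra-\E\la T,T'\ra|\le\frac pN\big(\|T\|\|T'\|+\|\nabla T\|\|\nabla T'\|\big)$.
\item Pointwise, $\sqrt p\,\la A,VA^\pw\ra=h(A)+(p-1)N^{-1/2}\delta(A^{\otimes p})$.
\item Write $G_t=e^{-t}G+\sqrt{1-e^{-2t}}\,\tilde G$ with $\tilde G$ an independent copy of $G$. Suppose $|T|,|T'|\le1$, and let $\varphi=\varphi(G,\tilde G)\in H^1$ have $\|\varphi\|\le2$. Then
\[
\big|\E\,\varphi^2\big[\la VT(G),VT'(G_t)\ra-e^{-t}\la T(G),T'(G_t)\ra\big]\big|\le C(\alpha+\alpha^2),
\]
where $N\alpha^2=\E\big[|\nabla\varphi|^2+\varphi^2(1+|\nabla T(G)|^2+|\nabla T'(G_t)|^2)\big]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply \eqref{eq:delta} and \eqref{eq:iota}. The trace terms sum to at most $\sum_i|(\nabla T)\iota_i||(\nabla T')\iota_i|\le|\nabla T||\nabla T'|$ in absolute value. The bound extends to $H^1$ by density.

For (b), put $u_i=\iota_iA^\pw$. Then $\sum_iA_iu_i=A^{\otimes p}$ and $p\sum_i\la\nabla A_i,u_i\ra=\dv A^{\otimes p}$. So \eqref{eq:delta} gives
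\[
\sum_iA_i\,\delta u_i=\delta(A^{\otimes p})+\tfrac1p\big(\la G,A^{\otimes p}\ra-\delta(A^{\otimes p})\big).
\]

For (c), define $\tilde V$ on the space of $(G,\tilde G)$ using the maps $I_2\otimes\iota_i$. They satisfy \eqref{eq:iota}, so (a) holds for $\tilde V$. By \eqref{eq:delta} and \eqref{eq:iota}, the vectors $\varphi\,VT(G)$ and $\tilde V(\varphi\,(1,0)\otimes T(G))$ differ by at most $\sqrt{p/N}|\nabla\varphi|$. The same holds for $T'(G_t)$ with $(e^{-t},\sqrt{1-e^{-2t}})$ in place of $(1,0)$. Now apply (a).
\end{proof}

\subsection{From Resolvents to Semigroups}

\begin{lemma}\label{lem:laplace}
Let $\varrho$ be a finite signed measure on $[0,\infty)$ with $|\varrho|([0,r])\le\sqrt{1+r}$ for all $r$. Let $\Xi(x)=\int(x+a)^{-1}\varrho(da)$. If $\int_1^\infty\Xi(x)^2x^{-3/2}dx\le\eps$, then $|\hat\varrho(1)|\le C\eps^{1/36}$.
\end{lemma}

\begin{proof}
For $x\ge1$, the growth bound gives $|\Xi(x)|\le C$ and $|\Xi'(x)|\le Cx^{-3/2}$. So the hypothesis implies $|\Xi(x)|^3\le C\eps x^{3/2}$, and
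\[
|\Xi(x)-\Xi(x+1)|\le C\min(\eps^{1/3}x^{1/2},x^{-3/2})\le C\eps^{1/12}x^{-1}.
\]
By Fubini,
\[
\int_0^\infty(e^{-t}-e^{-2t})\hat\varrho(t)^2dt=\int[\Xi(1+a)-\Xi(2+a)]\,\varrho(da)\le C\eps^{1/12}.
\]
Since $\hat\varrho$ and its derivative are bounded by $C$ on $[1,2]$, this yields $|\hat\varrho(1)|^3\le C\eps^{1/12}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(a) via Pinning}\label{sec:hard}

We replace $\gamma$ by a measure $\nu$ of small Fisher information, chosen so that overlaps concentrate along the Langevin dynamics of $\nu$. The spectrum of that dynamics then plays the role of the degree.

Let $L=\log\Lambda$. Suppose $A$ is deterministic, $S_A=2\|\nabla A\|^2$, and
\begin{equation}\label{eq:success}
\PP[h(A)\ge E]>(1+S_A)/(2\Lambda)
\end{equation}
for some $E\ge1$. It suffices to deduce $E\le\ALG-(\kappa-\eta)L^{-2}+C(\Lambda/N)^c$, because the theorem then follows by averaging over $\omega$. Note that \eqref{eq:success} forces $E\le K_0$. Put
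\[
\theta=\max\big((\Lambda/N)^{1/8},L^{-C_1}\big),\qquad\Lambda_1=\Lambda/\theta^3,
\]
where $C_1=C_1(p)$ is chosen at the end. We may assume $\theta\le1/10$, since otherwise $E\le K_0$ is enough.

\subsection{Choosing the Measure}

Replace $A$ by $P_\tau A$ for a sufficiently small $\tau$. Then $A\in C_b^\infty$, $|A|\le1$, $2\|\nabla A\|^2\le S_A$, and
\[
\PP[h(A)\ge E-\theta,\ \sK\le K_0]\ge(1+S_A)/(4\Lambda).
\]
Let $\bar h=\min(h(A),K_0)$. We consider probability measures $\nu=e^\psi\gamma$ with $\psi\in C_b^\infty$, and write
\[
I(\nu)=\E_\nu|\nabla\psi|^2,\qquad\cD(\nu)=\E_\nu|\nabla A|^2 .
\]
With $\chi(x)=\min(1,x_+)$, let $\varphi=\chi(2+(h(A)-E)/\theta)\,\chi(K_0+1-\sK)$. Then $\|\varphi\|^2\ge(1+S_A)/(4\Lambda)$ and $\|\nabla\varphi\|^2\le C(1+S_A)/\theta^2$. For small enough $t$, the measure $\nu_0\propto(P_t\varphi+t)^2\gamma$ therefore satisfies
\begin{equation}\label{eq:nu0}
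\E_{\nu_0}\bar h\ge E-3\theta,\qquad I(\nu_0)+\cD(\nu_0)\le C\theta\Lambda_1 .
\end{equation}

Let $\cL_\nu=\cL-\nabla\psi\cdot\nabla$ be the operator of the Dirichlet form $\E_\nu|\nabla f|^2$. For $\mu>0$ define
\begin{equation}\label{eq:Theta}
\Theta_\mu(\nu)=\max_{m\in H^1}\E_\nu\big[2\la A,m\ra-|m|^2-\mu^{-1}|\nabla m|^2\big]\in[0,1].
\end{equation}
The maximizer is $m_\mu=\mu(\mu+\cL_\nu)^{-1}A$. Let $\varpi(x)=\min(x^{1/2},x^{-1/2})$ and
\[
\Phi(\nu)=\E_\nu\bar h-\frac{\cD(\nu)+\theta^2I(\nu)}{\Lambda_1}+\theta\int_0^\infty(1+\Theta_\mu(\nu))^2\,\varpi(\mu/\Lambda_1)\frac{d\mu}\mu .
\]
The integral is at most $16$. Fix $\nu$ with $\Phi(\nu)\ge\sup\Phi-\theta^3/(N\Lambda_1)$. Comparing with \eqref{eq:nu0}, and using $\Lambda\le\theta^8N$, we get
\begin{equation}\label{eq:nu}
\E_\nu h(A)\ge E-C\theta,\qquad\cD(\nu)\le C\Lambda_1,\qquad I(\nu)\le C\Lambda_1/\theta^2\le C\theta^3N .
\end{equation}

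For the rest of this section, norms, expectations and covariances refer to $\nu$. Put $\|v\|_\mu^2=\|v\|^2+\mu^{-1}\|\nabla v\|^2$, and for scalar $f$ define
\[
\mathsf g_\mu(f)=\sup_{\|v\|_\mu\le1}\big(\mu^{-1}\E\la\Gamma(f,m_\mu),v\ra\big)^2+\Cov\big(f,\la A,m_\mu\ra\big)^2 .
\]

\begin{lemma}\label{lem:pin}
If $f\in C_b^\infty$ and $|f|\le1$, then
\[
\int_0^\infty\mathsf g_\mu(f)\,\varpi(\mu/\Lambda_1)\frac{d\mu}\mu\le\frac{C\theta}{\Lambda_1}\Big(\|\nabla f\|^2+\frac\theta N\Big).
\]
\end{lemma}

\begin{proof}
After centering and scaling, assume $\E f=0$ and $|f|\le1/2$. Let $\nu_\pm=(1\pm f)\nu$. Averaging over the sign preserves $\E\bar h$ and $\cD$. It increases $I$ by $\E[|\nabla f|^2/(1-f^2)]\le2\|\nabla f\|^2$.

Fix $\mu$, write $m=m_\mu$ and $\Theta=\Theta_\mu(\nu)$, and let $\mathsf x$ be the supremum in $\mathsf g_\mu(f)$. Testing the equation $A-m=\mu^{-1}\cL_\nu m$ against $fv$ gives
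\begin{equation}\label{eq:test}
\E f\big[\la A-m,v\ra-\mu^{-1}\la\nabla m,\nabla v\ra\big]=\mu^{-1}\E\la\Gamma(f,m),v\ra .
\end{equation}
Using $m$ as a trial function in \eqref{eq:Theta}, we get $\Theta_\mu(\nu_\pm)=\Theta\pm b+r_\pm$ with $r_\pm\ge0$, where by \eqref{eq:test}
\[
b=\Cov(f,\la A,m\ra)+\mu^{-1}\E\la\Gamma(f,m),m\ra .
\]
Since $\|m\|_\mu^2=\Theta\le1$, the squared covariance is at most $2b^2+2\mathsf x$. Using the trial functions $m\pm v$ instead gives
\[
\tfrac12(r_++r_-)\ge\sup_v\big(2\mu^{-1}\E\la\Gamma(f,m),v\ra-\|v\|_\mu^2\big)=\mathsf x .
\]
Consequently
\[
\tfrac12\sum_\pm(1+\Theta_\mu(\nu_\pm))^2-(1+\Theta)^2\ge r_++r_-+b^2/2\ge\mathsf g_\mu(f)/4 .
\]
The lemma now follows from $\frac12\sum_\pm\Phi(\nu_\pm)\le\Phi(\nu)+\theta^3/(N\Lambda_1)$.
\end{proof}

\subsection{Concentration of Overlaps}

Let $(X_t)$ be the stationary reversible diffusion with semigroup $P_t^\nu=e^{-t\cL_\nu}$. Its drift has bounded derivatives of every positive order, so $P_t^\nu$ preserves $C_b^\infty$. Put $R_s=\la A(X_0),A(X_s)\ra$ and $t_1=\theta^{1/2}/\Lambda_1$.

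\begin{lemma}\label{lem:conc}
For $t_1\le s\le1/\theta$, we have $\Var R_s\le C\theta^{1/144}$.
\end{lemma}

\begin{proof}
Let $t_1\le t\le1/\theta$, and let $f=P^\nu_tf_0$, where $f_0\in C_b^\infty$ has at most $N$ coordinates and $|f_0|\le1$. Then $\|\nabla f\|^2\le1/t$. For $x\ge1$ we have $\varpi(x/(t\Lambda_1))\ge x^{-1/2}\varpi(t\Lambda_1)$. Summing Lemma~\ref{lem:pin} over coordinates thus gives
\begin{equation}\label{eq:gsum}
\int_1^\infty\sum_i\mathsf g_{x/t}(f_i)\,x^{-3/2}dx\le\frac{C\theta}{t\Lambda_1\varpi(t\Lambda_1)}\le C\theta^{1/4}(t_1/t)^{1/2}.
\end{equation}

Let $\bar R=\la A,P_s^\nu A\ra$, so that $\bar R(X_0)=\E[R_s|X_0]$. The rule \eqref{eq:leibniz} also holds for $\cL_\nu$. Differentiating $P^\nu_{s-t}(P^\nu_tA\otimes P^\nu_tA)$ in $t$ therefore gives
\begin{equation}\label{eq:duhamel}
\E(R_s-\bar R(X_0))^2=2\int_0^s\E\big\la\Gamma(P_t^\nu A,P_t^\nu A),P^\nu_{s-t}A^{\otimes2}\big\ra\,dt .
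\end{equation}
Times $t\le t_1$ contribute at most $2t_1\cD(\nu)\le C\theta^{1/2}$. For $t>t_1$, let $f=P_t^\nu A$ and $v=P^\nu_{s-t}A^{\otimes2}$, and define a signed measure by
\[
\int\phi\,d\varrho=t\,\E\la\Gamma(f,\phi(t\cL_\nu)A),v\ra .
\]
If $|\phi|\le\mathbf 1_{[0,r]}$, then $\|\nabla\phi(t\cL_\nu)A\|^2\le r/t$. Since $|v|\le1$, it follows that $|\varrho|([0,r])\le\sqrt r$.

For $\mu=x/t$ we have $\Xi(x)=\mu^{-1}\E\la\Gamma(f,m_\mu),v\ra$. If $x\ge1$ then $\|v\|_\mu^2\le s/(s-t)$, so $\Xi(x)^2\le\frac s{s-t}\sum_i\mathsf g_\mu(f_i)$. By \eqref{eq:gsum} and Lemma~\ref{lem:laplace}, the integrand in \eqref{eq:duhamel} is at most
\[
Ct^{-1}\theta^{1/144}(t_1/t)^{1/72}\big(s/(s-t)\big)^{1/36}.
\]
Hence \eqref{eq:duhamel} is at most $C\theta^{1/144}$.

It remains to bound
\[
\Var\bar R=\Cov(P_s^\nu\bar R,\bar R)+\tfrac12\E(\bar R(X_0)-\bar R(X_s))^2 .
\]
By reversibility, the last term is at most twice \eqref{eq:duhamel}. For the first, take $f=P_s^\nu\bar R$ and $\int\phi\,d\varrho=\Cov(f,\la A,\phi(s\cL_\nu)A\ra)$. This measure has total variation at most $1$, and $\Xi(x)^2\le\mathsf g_{x/s}(f)$ for $x\ge1$. Apply \eqref{eq:gsum} and Lemma~\ref{lem:laplace} again.
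\end{proof}

\subsection{Finishing the Proof}

Let $\chi_t$ be the density of the law of $(X_0,X_t)$ relative to that of $(G,G_t)$. It is symmetric in its two arguments. Let $i(t)=\E|\nabla_2\log\chi_t(X_0,X_t)|^2$, where $\nabla_2$ acts on the second argument. The next bound is a standard entropy dissipation estimate; see e.g.\ \cite{LL}.

\begin{lemma}\label{lem:fisher}
For $s>0$, we have $\int_0^si(t)\,dt\le sI(\nu)$.
\end{lemma}

\begin{proof}
Write $\chi_t(x,y)=e^{\psi(x)}k_t(x,y)$, where $k_t$ is the ratio of the two transition densities. Girsanov's formula gives
\[
k_t(x,y)=e^{(\psi(y)-\psi(x))/2}\,\E\exp\int_0^tW(\beta_u)\,du,\qquad W=e^{-\psi/2}\cL e^{\psi/2},
\]
where $\beta$ is an Ornstein--Uhlenbeck bridge from $x$ to $y$. The bridge is affine in $(x,y)$, while $W$ and its derivatives grow at most linearly. So $k_t$, $1/k_t$ and their derivatives grow at most exponentially. We may therefore integrate by parts in the two Fokker--Planck equations, obtaining
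\[
\frac d{dt}\E\log k_t(X_0,X_t)=-i(t)+\E\la\nabla\psi(X_t),\nabla_2\log k_t(X_0,X_t)\ra\le\tfrac12\big(I(\nu)-i(t)\big).
\]
The relative entropy $\E\log k_t$ lies in $[0,tI(\nu)/4]$, again by Girsanov's formula. Integrating in $t$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $T=A^\pw$ and $Z=VT$. Let $w,z$ be the spectral measures of $A,Z$ for $\cL_\nu$. Thus $\hat w(s)=\E R_s$, $\hat z(s)=\E\la Z(X_0),Z(X_s)\ra$, and $\int a\,w(da)=\cD(\nu)$.

Given $s>0$, Lemma~\ref{lem:fisher} provides $t\in[(1-\theta)s,s]$ with $i(t)\le I(\nu)/\theta$. Apply Lemma~\ref{lem:V}(c) with $\varphi^2=\chi_t(G,G_t)$. By \eqref{eq:nu} and the symmetry of $\chi_t$, we have $\alpha\le C\theta$. Hence
\[
\hat z(s)\le\hat z(t)\le e^{-t}\E R_t^{p-1}+C\theta\le e^{-s}\E R_s^{p-1}+C\theta .
\]
The last step uses that $e^{-t}\E R_t^{p-1}=e^{-t}\E\la T,P^\nu_tT\ra$ is the Laplace transform of a subprobability measure.

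For $s\in[t_1,1/\theta]$, Lemma~\ref{lem:conc} gives $\E R_s^{p-1}\le\hat w(s)^{p-1}+C\theta^c$. This extends to $s<t_1$, because $\hat w$ decreases and $\E R_s^{p-1}-\E R_{t_1}^{p-1}\le t_1\|\nabla T\|^2\le C\theta^{1/2}$. For $s>1/\theta$ we have $e^{-s}\le\theta$. Altogether,
\[
\hat z(s)\le e^{-s}\hat w(s)^{p-1}+C\theta^c\qquad\text{for all }s>0 .
\]

Next, $|\E_\nu\delta(A^{\otimes p})|=|\E_\nu\la\nabla\psi,A^{\otimes p}\ra|\le I(\nu)^{1/2}$. Combine this with \eqref{eq:nu}, Lemma~\ref{lem:V}(b), Cauchy--Schwarz and Proposition~\ref{prop:upper}:
\[
E-C\theta\le\sqrt p\,\E\la A,Z\ra\le\frac12\int\frac{dw}g+\frac p2\int g\,dz\le\ALG-\frac{\kappa-\eta/2}{\log^2(C\Lambda_1)}+C\theta^{c}.
\]
Here $c$ does not depend on $C_1$, so we may take $C_1=3/c$. Then $\theta^c\le(\Lambda/N)^{c/8}+L^{-3}$ and $\log(C\Lambda_1)=L+O(\log L)$. This gives the required bound on $E$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(b) via Successive Bands}\label{sec:alg}

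We build an algorithm one degree at a time, taking each component proportional to the corresponding component of the cavity field. Errors in this recursion grow polynomially in the degree. To reach nearly linear degree we therefore restart it in stages. All expectations are again Gaussian.

\subsection{One Stage}

\begin{lemma}\label{lem:stage}
Let $x=x(G)$ be a unit vector with $1+\|\nabla x\|^2\le D_0\le N$. Let $q\in[0,1)$ and $D\ge1$, and let $w_0,\dots,w_D>0$ have sum $1-q$. There is a randomized algorithm $B$ such that, for every $t\ge0$ and with $r=\la x(G),x(G_t)\ra$,
\begin{align}
\la B(G),B(G_t)\ra&\approx qr+\sum_dw_de^{-td}\phi_d(r),\label{eq:ov}\\
h(B)&\approx q^{p/2}h(x)+\cE_q(w).\label{eq:en}
\end{align}
Here $\phi_d$ is a probability generating polynomial of degree at most $(p-2)d$, and $\approx$ denotes an $L^1$ error of at most $CD^C(D_0/N)^c$. In particular,
\begin{equation}\label{eq:st}
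\E|B(G)-B(G_t)|^2\le CtDD_0+CD^C(D_0/N)^c .
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{eq:st} follows from \eqref{eq:ov}, since $\E(1-r)\le tD_0$. Put $\eps=(D_0/N)^{1/2}$ and $\tau=\eps/D_0$, so that also $1/(N\tau)=\eps$.

\emph{Step 1: a pointwise isometry.} Let $T,T'$ be images under $P_\tau$ of maps bounded by $1$. Put $Z=VT(G)$, $Z'=VT'(G_t)$ and $\Delta=\la Z,Z'\ra-e^{-t}\la T(G),T'(G_t)\ra$. Applying Lemma~\ref{lem:V}(a) in each chaos gives $\|Z\|\le C$ and $\|\nabla Z\|^2\le C/\tau$, and likewise for $Z'$.

Use Lemma~\ref{lem:V}(c) with $\varphi^2=2+\Delta/(1+|Z|^2+|Z'|^2)\in[1,3]$, and again with $\varphi^2=2$. In both cases $\alpha^2\le C\eps$. Subtracting gives $\E[\Delta^2/(1+|Z|^2+|Z'|^2)]\le C\eps^{1/2}$. By Cauchy--Schwarz and \eqref{eq:delta},
\begin{equation}\label{eq:fresh}
\E|\Delta|\le C\eps^{1/4},\qquad\E\la e_i,Z\ra^2\le C\eps\quad(i\le N).
\end{equation}

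\emph{Step 2: the recursion.} Let $n=(p-1)D+1$, take orthonormal vectors $\se_*,\se_0,\dots,\se_n$, and set $a=\sum_d\sqrt{w_d}\,\se_d$. With $z_d>0$ as in \eqref{eq:Eq}, write
\[
(\sqrt q\,\se_*+a)^\pw-(\sqrt q\,\se_*)^\pw=\sum_{d=1}^n\sqrt{z_d}\,J\se_d,\qquad J\se_0=0 .
\]
Here $J\se_d$ is a symmetric unit tensor. It is supported on multi-indices that have at least one numerical entry, and whose numerical entries sum to $d-1$. Thus $J$ is a partial isometry.

Let $K=\lceil\eps^{-1/16}\rceil$. We define $N\times(n+1)$ matrices $U_s^k(G)$ for $1\le s\le K$. Start from $U_s^0=0$ and set
\[
\tilde U_s^{k+1}=e_s\se_0^\top+VP_\tau\big([x,U_s^k]^\pw J\big),\qquad
U_s^{k+1}=\frac{(I-xx^\top)\tilde U_s^{k+1}}{\max\big(1,\|[\tilde U_1^{k+1},\dots,\tilde U_K^{k+1}]\|_\op\big)},
\]
where $V$ acts on each column. By construction, $[x,U_1^k,\dots,U_K^k]$ is a contraction. Hence so is the concatenation over $s$ of $[x,U_s^k]^\pw J$, because different $s$ use disjoint multi-indices. This property survives the averaging $P_\tau$. By \eqref{eq:fresh}, the square of the denominator is then within $CK^2n^2\eps^{1/4}$ of $1$ in $L^1$.

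Now let $s$ be uniformly random, and drop it from the notation. For any vector $u$ not depending on $s$, the contraction property gives
\begin{equation}\label{eq:bessel}
\E_s|(U^k)^\top u|^2\le|u|^2/K .
\end{equation}
The same estimate controls the effect of the projection $I-xx^\top$. Therefore $U^k\approx\tilde U^k$, also in $L^2$, uniformly in $k\ge1$. We define $B=\sqrt q\,x+U^{n+1}a$, so $|B|\le1$.

\emph{Step 3: overlaps.} Let $Q^{k,l}=U^k(G)^\top U^l(G_t)$ and
\[
\cT_{t,r}(Q)=\se_0\se_0^\top+e^{-t}J^\top(r\oplus Q)^\pw J .
\]
Run the Ornstein--Uhlenbeck process independently from $G$ and from $G_t$ for time $\tau$. The resulting pair has correlation $e^{-t-2\tau}$, and we mark quantities evaluated at it by a check. By \eqref{eq:fresh} and \eqref{eq:bessel}, uniformly in $k,l,t$,
\begin{equation}\label{eq:rec}
Q^{k+1,l+1}\approx\E\big[\cT_{t,\check r}(\check Q^{k,l})\,\big|\,G,G_t,s\big].
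\end{equation}

Let $M=\mathrm{diag}(1+(p-2)d)_{0\le d\le n}$ and $\|Q\|_*=\|M^{-1/2}QM^{-1/2}\|_\op$. Let $M_j$ denote $0\oplus M$ acting on the $j$-th tensor factor. The support of $J\se_d$ shows that $\sum_jJ^\top M_jJ\preceq M$. For contractions $Q,Q'$ and vectors $u,v$, telescoping and Cauchy--Schwarz give
\[
\big|\la u,(\cT_{t,r}(Q)-\cT_{t,r}(Q'))v\ra\big|\le\|Q-Q'\|_*\sum_j|M_j^{1/2}Ju||M_j^{1/2}Jv|\le\|Q-Q'\|_*|M^{1/2}u||M^{1/2}v| .
\]
So $\cT_{t,r}$ is $1$-Lipschitz for $\|\cdot\|_*$ on the set of contractions, which it preserves.

By induction, $\cT_{t,r}^k(0)$ is diagonal with entries $e^{-td}\phi_{d,k}(r)$. Each $\phi_{d,k}$ has degree at most $(p-2)d$, and has nonnegative coefficients with sum at most $1$. For $k>d$ it does not depend on $k$ and equals $1$ at $r=1$; call it $\phi_d$. Since $\E|r-\check r|\le C\eps^{1/2}$, it follows that $\cT_{t,\check r}(\cT^k_{t+2\tau,\check r}(0))\approx\cT_{t,r}^{k+1}(0)$.

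Together with \eqref{eq:rec}, this shows that $\sup_{t\ge0,\,l\ge k}\E\|Q^{k,l}-\cT^k_{t,r}(0)\|_*$ increases by at most $CD^C\eps^c$ when $k$ increases by one. It vanishes at $k=0$. Hence
\begin{equation}\label{eq:Q}
Q^{n+1,l}\approx\mathrm{diag}\big(e^{-td}\phi_d(r)\big)\qquad(l\ge n+1).
\end{equation}
This and \eqref{eq:bessel} prove \eqref{eq:ov}.

\emph{Step 4: energy.} Let $y$ be $x$ or $B$, and put $y'=P_\tau y$. In both cases $\E|y(G)-y(G_\tau)|^2\approx0$. Thus $y'\approx y$ and $y'^\pw\approx y^\pw\approx P_\tau y^\pw$ in $L^2$. The smoothed maps have squared gradient norm at most $C/\tau=C\eps N$. So \eqref{eq:delta} and Lemma~\ref{lem:V}(a),(b) give
\[
h(y)\approx h(y')\approx\sqrt p\,\la y',Vy'^\pw\ra\approx\sqrt p\,\la y,VP_\tau y^\pw\ra .
\]
By the definition of $J$,
\[
VP_\tau B^\pw=q^{(p-1)/2}\,VP_\tau x^\pw+\sum_{d=1}^n\sqrt{z_d}\,\tilde U^{n+2}\se_d .
\]
Take the inner product with $B$. The first term is nearly orthogonal to $U^{n+1}a$, by \eqref{eq:bessel}. In the second, replace $\tilde U^{n+2}$ by $U^{n+2}$, whose columns are orthogonal to $x$, and use \eqref{eq:Q} at $t=0$. This gives \eqref{eq:en}.
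\end{proof}

\subsection{Combining the Stages}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Fix a small $\eta'>0$ and put $L=(1-\eta')\log D$. Fix $b<1$ close to $1$, depending on $\eta'$, and let $q=b^{6/p}$. Let $m=O(\log L)$ be the least integer with $b^m\le L^{-3/4}$. We construct unit vectors $x_m,\dots,x_0$, starting from a constant $x_m$, with $1+\|\nabla x_i\|^2\le D_i$ and $D_m=1$.

Given $x_{i+1}$, apply Lemma~\ref{lem:stage} with degree $d_i=\lceil\exp((1-b)b^iL)\rceil$ and the weights $w^{(i)}$ from Proposition~\ref{prop:lower}. We will have $D_{i+1}\le D^{1-\eta'/2}$. So the error in the lemma is at most $CD^{C(1-b)-c\eta'/2}\le L^{-10}$, if $b$ is close enough to $1$ and $D$ is large. Let $t=L^{-10}/(d_iD_{i+1})$, take an independent $\zeta\sim\mathcal N(0,I/N)$, and set
\[
x_i=\frac{P_tB+L^{-5}\zeta}{|P_tB+L^{-5}\zeta|}.
\]
By \eqref{eq:st} and the case $t=0$ of \eqref{eq:ov}, we have $\E|x_i-B|^2\le CL^{-10}$. Since $\E|u+\zeta|^{-2}\le\E|\zeta|^{-2}\le2$ for every fixed $u$, we also have $\E|\nabla x_i|^2\le2L^{10}/t$. By Markov's inequality, we can fix the auxiliary randomness so that $D_i=CL^{20}d_iD_{i+1}$ is a valid choice and
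\[
\E\big|h(x_i)-b^3h(x_{i+1})-\cE_q(w^{(i)})\big|\le CL^{-5}.
\]
In particular $\log D_i\le L+O(\log^2L)$, which justifies the bound on $D_{i+1}$ used above.

Since $\E|h(x_m)|\le N^{-1/2}$, the energy $h(x_0)$ is within $O(L^{-5}\log L)$ in $L^1$ of
\[
\sum_{i<m}b^{3i}\cE_q(w^{(i)})\ge(1-b^{3m})\ALG-\sum_{i<m}b^{3i}\,\frac{(1-b)^3\kappa+o(1)}{(1-b)^2b^{2i}L^2}\ge\ALG-\frac{\kappa+o(1)}{L^2}.
\]
Here we used that $\min_id_i\to\infty$ and $b^{3m}\le L^{-9/4}$. Finally let $F=\Pi_{\le D}x_0$. It is $1$-regular, and $\|F-x_0\|^2\le\|\nabla x_0\|^2/D\le L^{-10}$. Rounding only moves $F$ closer to $x_0$. By Markov's inequality, the energy of the rounding is within $L^{-3}$ of the sum above with probability at least $1-1/\log D$. Taking $\eta'$ small completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:exact} via Diffuse Polynomials}\label{sec:exact}

At bounded degree, overlaps fail to concentrate only because of finitely many scalar statistics of $G$. Freezing these statistics gives a random degree distribution.

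\begin{proposition}\label{prop:structure}
For fixed $D$ there is a sequence $\eta_N\to0$ with the following property. For every deterministic degree $D$ polynomial $F$ with $\|F\|\le1$, there is a random $w=w(G)\in[0,\infty)^{D+1}$ with
\[
\E\Big||F|^2-\sum_dw_d\Big|\le\eta_N,\qquad\E\sum_dd\,w_d\le\|\nabla F\|^2+\eta_N,\qquad\E\big(h(F)-\cE(w)\big)_+\le\eta_N .
\]
\end{proposition}

\begin{proof}
Suppose this fails with a fixed error $\eta>0$ along a subsequence. Take limits along a nonprincipal ultrafilter on that subsequence. We work with $L^2$-bounded sequences of polynomials of bounded degree, modulo sequences tending to zero. Each chaos then becomes a Hilbert space. By hypercontractivity, boundedness and convergence in $L^2$ imply the same in every $L^r$, also for gradients. Call an $\R^N$-valued sequence $B$ \emph{diffuse} if $\|\Gamma(f,B)\|\to0$ for every scalar sequence $f$.

\emph{Step 1: decomposition.} We claim that every $\R^N$-valued sequence of degree at most $d$ is a limit of finite sums $\sum_kf_kB_k$. Here each $B_k$ is diffuse and lies in a single chaos $d_k$, and $f_k$ is scalar of degree at most $d-d_k$.

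We induct on $d$, the case $d=0$ being trivial. Consider the elements $\Pi_d(fQ)$, where $f$ is scalar in chaos $j\ge1$ and $Q$ is $\R^N$-valued in chaos $d-j$. They satisfy the claim, by the inductive hypothesis applied to $Q$ and to $fQ-\Pi_d(fQ)$. Now let $B$ lie in chaos $d$ and be orthogonal to all of them. View the kernel of $B$ as a matrix, with $j$ Gaussian indices on one side and all other indices on the other. Orthogonality says that its operator norm tends to zero, for each $1\le j\le d$. By the product formula for multiple Wiener integrals, $\Gamma(f,B)$ is a combination of contractions of the kernels of $f$ and $B$ over at least one index. So $B$ is diffuse, and the claim follows.

Since we have a fixed error $\eta$ to spare, we may now assume $F=\sum_kf_kB_k$.

\emph{Step 2: concentration.} If $f=\la B_k,B_l\ra$, then
\[
|\nabla f|^2=\la\Gamma(f,B_k),B_l\ra+\la B_k,\Gamma(f,B_l)\ra\to0\quad\text{in }L^1 .
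\]
So $\Var f\to0$ by the Poincar\'e inequality. The same holds for $f=N^{-1/2}\la G,B_{k_1}\otimes\dots\otimes B_{k_p}\ra$. Indeed $|f|\le\sK\prod_j|B_{k_j}|$, and
\[
|\nabla f|^2\le N^{-1/2}|\nabla f|\prod_j|B_{k_j}|+\sK\sum_j|\Gamma(f,B_{k_j})|\prod_{i\ne j}|B_{k_i}| .
\]

\emph{Step 3: fixed coefficients.} For a bounded deterministic coefficient vector $u$, let $B=\sum_ku_kB_k$ and $w_d(u)=\|\Pi_dB\|^2$. Diffuseness means that $f\mapsto\Gamma(f,B_l)$ has operator norm $o(1)$ on scalar polynomials of degree at most $D$. Summing over the coordinates of $B_k$ gives $\|\Gamma(B_k,B_l)\|\to0$.

By \eqref{eq:leibniz}, each product $\Pi_{j_1}B\otimes\dots\otimes\Pi_{j_{p-1}}B$ is therefore within $o(1)$ of chaos $j_1+\dots+j_{p-1}$. By Step 2, these products are asymptotically orthogonal, with squared norms $\prod_iw_{j_i}(u)+o(1)$. Hence $\|\Pi_dB^\pw\|^2=(w(u)^{*(p-1)})_d+o(1)$. Lemma~\ref{lem:V}(a),(b) now give
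\[
\E h(B)=\sqrt p\sum_{d\ge1}\E\la\Pi_dB,V\Pi_{d-1}B^\pw\ra\le\cE(w(u))+o(1).
\]
The vector $u$ may depend on $N$, so by homogeneity the error is $o(1)|u|^p$ uniformly over all $u$.

\emph{Step 4: conclusion.} Take $w=w(u)$ at the random point $u_k=f_k(G)$. Steps 2 and 3 give the first and third inequalities with error $o(1)$. For the second, expand $\nabla F$. The cross terms between $f_k\nabla B_k$ and $B_l\otimes\nabla f_l$ vanish by diffuseness. Integrating by parts and using diffuseness again,
\[
\|\nabla F\|^2\ge\sum_{k,l}\E f_kf_l\la\nabla B_k,\nabla B_l\ra-o(1)=\sum_{k,l}d_k\,\E f_kf_l\la B_k,B_l\ra-o(1)=\E\sum_dd\,w_d-o(1).
\]
This contradicts the choice of the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The functional $\cE$ is increasing, homogeneous of degree $p/2$, and continuous on $\ell^1$. Probability vectors with mean at most a given number form an $\ell^1$-compact set. Hence $\DEG$ is positive and left-continuous on $(0,\infty)$.

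\emph{Hardness in (a).} Condition on $\omega$. Unless $F=0$, scale so that $\|F\|=1$. Proposition~\ref{prop:structure}, applied to $\pm F$, gives $h(\pm F)\le\ALG_D|F|^p+o_\PP(1)$ uniformly in $F$. The Carbery--Wright inequality \cite{CW}, applied to the degree $2D$ polynomial $|F|^2$ of mean one, states that $\PP[|F|^2\le t]\le CDt^{1/(2D)}$. So $h(\pm F/|F|)\le\ALG_D+o_\PP(1)$. The claim follows by homogeneity of $h$.

\emph{Hardness in (b).} Fix $D$ and let $F=\Pi_{\le D}A$. In \eqref{eq:NS}, let $N\to\infty$ and then $t\to0$. This gives $\limsup_N\sum_d\min(d,D)\|\Pi_dA\|^2\le S/2$. Thus
\[
\|\nabla F\|^2\le S/2+o(1),\qquad\|A-F\|^2\le S/(2D)+o(1).
\]
Apply Proposition~\ref{prop:structure} for each $\omega$. Fix $0<E'<E$ and a small $\eta>0$. Outside an event of probability $S/(2D\eta^2)+o(1)$, the inequality $h(A)\ge E$ implies $\cE(w)\ge E-C\eta$ and $\sum_dw_d\le1+C\eta$. Divide $w$ by $1+C\eta$ and put the missing mass at $0$. For small $\eta$, this shows that $\sum_dd\,w_d\ge\DEG(E')$. By Markov's inequality,
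\[
\limsup_{N\to\infty}\PP[h(A)\ge E]\le\frac S{2\,\DEG(E')}+\frac S{2D\eta^2}.
\]
Let $D\to\infty$ and then $E'\uparrow E$.

\emph{The algorithms.} Let $w$ be a probability vector on $\{0,\dots,D\}$. Apply Lemma~\ref{lem:stage} with $q=0$, constant $x$ and $D_0=1$. Its errors are uniform in $w$, so zero entries can be handled by a vanishing perturbation. We get $h(B)\to\cE(w)$ in $L^1$, and $\sum_de^{-td}\|\Pi_dB\|^2\to\sum_de^{-td}w_d$ for every $t\ge0$. Hence $F=\Pi_{\le D}B$ satisfies $\|F-B\|\to0$ and $\|\nabla F\|^2\to\sum_dd\,w_d$. Its rounding $A$ has $h(A)\to\cE(w)$ in probability, which completes (a).

Rounding is $1$-Lipschitz. So running $A$ with probability $\min(1,S/(2\|\nabla F\|^2))$, and otherwise returning $0$, is $S$-stable. If $\DEG(E)<\infty$, choose finitely supported $w$ with $\cE(w)\ge E-\eta$ and mean at most $\DEG(E)+\eta$. Letting $\eta\to0$ slowly with $N$ completes (b).
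\end{proof}

\section{Deferred Proofs}\label{sec:deferred}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $L=\log\Lambda$ and $q(s)=\hat w(s)$. We may increase $\vartheta$ so that $\vartheta\ge L^{-3}$. Let $\xi$ be a standard exponential variable, and put
\[
y(s)=\vartheta+Y(q(s))\mathbf 1_{s<L},\qquad g(a)=\E\frac1{y(\xi/a)},\qquad\cJ(a)=\E\,y(\xi/a)-\frac1{g(a)}\ge0,
\]
with $y(\infty)=\vartheta$.

\emph{Step 1: the first order bound.} The increasing function $1/y$ is the distribution function of a measure $\varrho$ on $[0,L]$ of mass $1/\vartheta$, and $g=\hat\varrho$. Since $(pq^{p-1})'=Y(q)^2$, integration by parts gives
\[
p\int g\,dz=p\int\hat z\,d\varrho\le\int_{[0,L)}pq^{p-1}d\varrho+C\vartheta\le\int_0^{q(L)}Y+\int_{q(L)}^{q(0)}Y+C\vartheta .
\]
For the boundary term we used $pq^{p-1}/Y(q)\le\int_0^qY$. Also $\int ae^{-sa}w(da)=-q'(s)$, so $\int\E\,y(\xi/a)\,w(da)\le\vartheta+\int_{q(L)}^{q(0)}Y$. Thus
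\[
\frac12\int\frac{dw}g+\frac p2\int g\,dz\le\ALG-\Delta+C\vartheta,\qquad
\Delta=\int_{q(0)}^1Y+\frac12\int_0^{q(L)}Y+\frac12\int\cJ\,dw .
\]
This is enough if $\vartheta\ge L^{-2}$. It remains to prove $\liminf L^2\Delta\ge\kappa$ along any sequence with $L\to\infty$, $\vartheta\to0$ and $\Delta=O(L^{-2})$. Along such a sequence, $q(0)\to1$ and $q(L)\to0$.

\emph{Step 2: a lower bound for $\cJ$.} Let $\ell=\E\log\xi-\log\xi$, which has variance $\pi^2/6$, and write $y_a=y(\xi/a)$. We have $\cJ(a)=\min_u\E[(y_a-u)^2/y_a]$. So Cauchy--Schwarz and Fubini give
\begin{equation}\label{eq:J}
\cJ(a)\ge\frac{\E[y_a\ell]^2}{\E[y_a\ell^2]},\qquad\E[y_a\ell]\ge\int_0^L\Psi(sa)\,Y'(q(s))\,|q'(s)|\,ds,
\end{equation}
where $\Psi(u)=\E[\ell;\xi<u]$. For $u>0$ we have $0<\Psi(u)\le C\min(u^{1/2},u^{-1/2})$. Moreover,
\[
\int_0^\infty\Psi(sa)\,be^{-sb}ds=\E[\ell e^{-b\xi/a}]=\frac a{a+b}\log\frac{a+b}a=:k(a,b).
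\]

\emph{Step 3: $w$ is spread out.} Let $x\ge2/L$ and $\mu=w([x,2x])$. For $s\in[1/(2x),1/x]$ we have $q(s)\ge c\mu$ and $|q'(s)|\ge cx\mu$. Since $Y'(q)\ge cq^{p/2}$, the bound \eqref{eq:J} gives $\cJ\ge c\mu^{p+2}$ on $[x,2x]$. So $\mu^{p+3}\le C\Delta=O(L^{-2})$. Also $w([0,4/L])\le e^4q(L)\to0$. Therefore
\begin{equation}\label{eq:spread}
\sup_{x>0}w([xL^{-7},xL^7])\to0 .
\end{equation}

\emph{Step 4: the sharp constant.} Fix an integer $m\ge3$. For $1\le i\le m-2$, let $w_i$ be the part of $w$ between the quantile levels $i/m$ and $(i+1)/m$, splitting atoms if needed. It has mass $1/m$ and lives on $[b_i,b_{i+1}]$, where the $b_i$ are the quantiles. For large $L$ we have $b_1\ge1/L$, and $b_{m-1}\le2m\Lambda$ by Markov's inequality. So the lengths $\lambda_i=\log(b_{i+1}/b_i)+2\sqrt L$ sum to at most $(1+o(1))L$.

By \eqref{eq:spread}, for $s\in[L^{-6}/b_{i+1},L^6/b_i]$ the value $q(s)$ is within $o(1)$ of $[i/m,(i+1)/m]$. In particular these $s$ are smaller than $L$. For all other $s$, and $a\in[b_i,b_{i+1}]$, we have $\Psi(sa)\le CL^{-3}$. Let $\overline Y_i$ be the maximum of $Y$ on $[i/m,(i+1)/m]$, and $\underline Y_i'$ the minimum of $Y'$ there. Using $|q'|\ge|\hat w_i'|$, we get, uniformly in $a\in[b_i,b_{i+1}]$,
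\begin{equation}\label{eq:block}
\E[y_a\ell^2]\le\frac{\pi^2}6\overline Y_i+o(1),\qquad\E[y_a\ell]\ge(\underline Y_i'-o(1))\Big(\int k(a,b)\,w_i(db)-CL^{-3}\Big).
\end{equation}

The symmetrization $\bar k$ of $k$ is a product of positive semidefinite kernels:
\[
\bar k(a,b)=\frac1{2(a+b)}\int_0^\infty(1-e^{-sa})(1-e^{-sb})\frac{ds}{s^2}.
\]
So it is positive semidefinite. It depends only on $b/a$, and
\[
\int_0^\infty\bar k(a,b)\,\frac{db}b=\int_0^\infty\frac{\log(1+r)}{r(1+r)}\,dr=\frac{\pi^2}6 .
\]
Apply Cauchy--Schwarz for this kernel to $w_i$ and to the measure $db/b$ on $[b_ie^{-\sqrt L},b_{i+1}e^{\sqrt L}]$. The result is
\[
\iint k\,dw_i\,dw_i\ge\frac{\pi^2/6-o(1)}{m^2\lambda_i},
\]
which dominates the term $L^{-3}$ in \eqref{eq:block}. By \eqref{eq:J}, \eqref{eq:block} and Jensen's inequality,
\[
\int\cJ\,dw_i\ge(1-o(1))\,\frac{\pi^2}6\,\frac{(\underline Y_i')^2}{\overline Y_i\,m^3\lambda_i^2}.
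\]
H\"older's inequality gives $\sum_ic_i^3/\lambda_i^2\ge(\sum_ic_i)^3/(\sum_i\lambda_i)^2$ for $c_i\ge0$. Hence
\[
\liminf L^2\Delta\ge\frac{\pi^2}{12}\Big(\frac1m\sum_{i=1}^{m-2}\big((\underline Y_i')^2/\overline Y_i\big)^{1/3}\Big)^3 .
\]
By \eqref{eq:Y}, the right side tends to $\kappa$ as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix a smooth bijection $f:[0,1]\to[q,1]$ with $f'>0$ on $(0,1)$ and $f'(0)=f''(0)=f'(1)=0$. Put $L=\log(D+2)$, $F(x)=f(x/L)$ and $\rho=F'$, so that $F^{(k)}=O(L^{-k})$. Choose $w$ so that the probability vector $q\mathbf 1_0+w$ has distribution function $n\mapsto F(\log(n+2))$ on $\{0,\dots,D\}$. Let $\Sigma_j$ be a sum of $j$ independent samples from this vector, and set
\[
F_j=F^j-\frac{\pi^2}6\binom j2F^{j-2}\rho^2 .
\]
We claim that, uniformly for $L^{10j}\le n\le D$ and with $x=\log(n+2)$,
\begin{equation}\label{eq:conv}
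\PP[\Sigma_j\le n]=F_j(x)+o(L^{-2}),\qquad n\,\PP[\Sigma_j=n]=F_j'(x)+o(L^{-3}).
\end{equation}

This holds for $j=1$, since $nw_n=\rho(x)+O(1/n)$. For the inductive step, use the identities
\begin{align*}
\PP[\Sigma_{j+1}\le n]&=\E\big[F(\log(n-\Sigma_j+2));\ \Sigma_j\le n\big],\\
n\,\PP[\Sigma_{j+1}=n]&=(j+1)\,\E\big[(n-\Sigma_j)w_{n-\Sigma_j};\ \Sigma_j\le n\big].
\end{align*}
In each expectation, subtract the value of the integrand at $\Sigma_j=0$, and write $\Sigma_j=un$. The range $u\le L^{-5}$ contributes $O(L^{-5})$, since the integrand changes by only that much. The range $u\ge1-L^{-5}$ has probability $O(L^{-5})$ by \eqref{eq:conv}.

In between, let $\phi=F$ for the first identity and $\phi=\rho$ for the second. The integrand changes by $\phi'(x)\log(1-u)+O(\|\phi''\|_\infty\log^2L)$. By \eqref{eq:conv}, the law of $u$ is a discretization of $\big(jF(x)^{j-1}\rho(x)+o(L^{-1})\big)\,du/u$. Since $\int_0^1\log(1-u)\,du/u=-\pi^2/6$, each expectation equals
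\[
\phi\,\PP[\Sigma_j\le n]-\frac{\pi^2}6\,jF^{j-1}\rho\,\phi',
\]
up to errors $o(L^{-2})$ and $o(L^{-3})$ respectively. Substituting \eqref{eq:conv} for $j$ gives \eqref{eq:conv} for $j+1$.

Take $j=p-1$ and $L^{10p}\le n<D$, and evaluate $Y,Y'$ at $F(x)$. Since $p\binom{p-1}2F^{p-3}=YY'$, we obtain
\[
a:=Y\,nw_{n+1}=Y\rho+o(L^{-3}),\qquad
b:=\frac{p\,nz_{n+1}}Y=Y\rho-\frac{\pi^2}{6Y}\frac d{dx}(YY'\rho^2)+o(L^{-3}).
\]
The corresponding term of $\cE_q(w)$ is $\sqrt{ab}/n$. We have $2\sqrt{ab}\ge a+b-\min(|a-b|,(a-b)^2/a)$. The minimum is $O(L^{-3})$ everywhere, and it is $O(L^{-5})$ when $x/L$ lies in a compact subset of $(0,1)$. So its total contribution is $o(L^{-2})$. The mass of $w$ below $L^{10p}$ is $O(L^{-3}\log^3L)$.

Summing over $n$ and integrating by parts, we conclude that
\[
\cE_q(w)\ge\int_q^1Y-\frac{\pi^2}{12L^2}\int_0^1\frac{Y'(f(u))^2}{Y(f(u))}\,f'(u)^3\,du-o(L^{-2}).
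\]
The last integrand is the cube of the derivative of $u\mapsto\int_q^{f(u)}(Y'^2/Y)^{1/3}$. We may choose $f$ so that this derivative stays bounded, and is constant outside arbitrarily small neighborhoods of $0$ and $1$. The integral then approaches $\big(\int_q^1(Y'^2/Y)^{1/3}\big)^3$, and \eqref{eq:Y} completes the proof.
\end{proof}

\end{document}
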